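\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{observation}[thm]{Observation}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\one}{\mathbf{1}}

\title{Fractional shadows and\\ Cops and Robber with few moving cops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The known strategies that capture a robber in an arbitrary $n$-vertex graph with $o(n)$ cops move more and more cops at once as $n$ grows. We introduce fractional shadows, and prove a duality between the shadows of a cop and those obtained when he and the robber exchange roles. As an application, we show that for $2\le k\le n$, $O(nk^{-1/3}\log^{5/3}k)$ cops can capture a robber in any connected $n$-vertex graph when at most $k$ of them may move in a turn. This is a local form of the recently proved weak Meyniel conjecture. We also show that $\Omega(n/k)$ cops may be needed.
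\end{abstract}

\section{Introduction}

In the game of \emph{cops and robber}, which goes back to Quilliot \cite{Qu}, Nowakowski and Winkler \cite{NW} and Aigner and Fromme \cite{AF}, several cops and then one robber choose vertices of a connected graph $G$. The two sides take turns, beginning with the cops. In a turn, each piece of the side to play either crosses an edge or stays where it is. The robber is \emph{captured} when he shares a vertex with a cop. The \emph{cop number} $c(G)$ is the least number of cops that can force a capture.

The central problem about the game is Meyniel's conjecture (see \cite{Fr}) that $c(G)=O(\sqrt n)$ for graphs of order $n$. For a long time the best upper bound was $n2^{-(1-o(1))\sqrt{\log_2 n}}$, due to Lu and Peng \cite{LP} and Scott and Sudakov \cite{SS}. Very recently, Erde \cite{Er} proved that $c(G)=O(n^{3/4}\log n)$, and reported that Geneson had independently found essentially the same bound. This settled the \emph{weak Meyniel conjecture}, which asked for a bound of the form $n^{1-\varepsilon}$. In these strategies, nearly all of the cops may have to move in the same turn.

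Offner and Ojakian \cite{OO} began the study of games in which this is forbidden. The \emph{$k$-cops-move number} $c_k(G)$ is the least number of cops that can force a capture if at most $k$ of them change position in any turn. The restriction can be very costly: for the hypercube of order $n$, $c(G)$ is logarithmic, while $c_1(G)\ge n/\log^{O(1)}n$ \cite{BBKP}. On the other hand, Gonz\'alez Hermosillo de la Maza and Mohar \cite{GM} proved that $c_2(G)\le3$ for planar graphs, and Lehner and Sun \cite{LS} extended this to the torus, the Klein bottle and the projective plane. For general graphs, we know of no earlier result showing that any fixed number of moving cops brings the total below $\varepsilon n$ for small $\varepsilon$.

In this paper we show that the saving is polynomial in the number of moving cops, however large the graph is. Our main result, Theorem \ref{main}, states that
\begin{equation}\label{eq:intro}
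c_k(G)=O\left(\frac{n\log^{5/3}k}{k^{1/3}}\right)\qquad\text{for all } 2\le k\le n .
\end{equation}
Theorem \ref{lower} gives graphs with $c_k(G)=\Omega(n/k)$ whenever $k$ is at most a small multiple of $\sqrt n$. So the number of cops that must be allowed to move, if $\varepsilon n$ cops are to win on all large graphs, lies between $\Omega(\varepsilon^{-1})$ and $\varepsilon^{-3-o(1)}$. The weak Meyniel conjecture is the case $k=n$ of (\ref{eq:intro}), where the exponent is $2/3$. We do not determine the best power of $k$ in (\ref{eq:intro}), and we do not prove Meyniel's conjecture.

The main tool of \cite{GM} is the \emph{wide shadow}, the set of positions from which a cop protects every vertex of a subgraph. It is used there to show that the graphs which one cop can guard in every isometric embedding are the Helly graphs. This kind of guarding does not go much further: Theorem \ref{sun} shows that an isometric, chordal, outerplanar subgraph may need linearly many guards. We therefore ask less of a cop. He protects a vertex only at a prescribed time, and only with some probability. We call the resulting vectors of probabilities \emph{fractional shadows}. Their key property, Theorem \ref{dual}, says that if a cop at $b$ does badly against a robber at $a$, then a cop at $a$ does well against a robber at $b$.

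The closest earlier work is Erde's proof \cite{Er}, in which one cop intercepts a robber of known distribution with probability $\Omega(n^{-1/2})$. That cop may travel across the whole graph, and the proof pays for every walk of the robber separately. Our cops start close to their targets, and their guarantees hold against all walks at once. We borrow several standard ideas. Antiblocking is due to Fulkerson \cite{Fu}, and the factorization in Corollary \ref{split} follows Csisz\'ar, K\"orner, Lov\'asz, Marton and Simonyi \cite{CKLMS}. The potential in Lemma \ref{round} is of Erd\H{o}s--Selfridge type \cite{ES}. Randomly placed cops are matched to vertices as in \cite{LP,SS}. The use of balls containing a fixed number of marked vertices, with repeated sampling among the vertices not yet served, is inspired by the routing schemes of Thorup and Zwick \cite{TZ}.

\subsection{Basic notation}

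Graphs are finite, undirected and connected. We write $d(u,v)$ for distance, $N^t[v]$ for the set of vertices at distance at most $t$ from $v$, and $N[v]=N^1[v]$. The set of neighbors of $v$ is $N(v)$. If $x$ is a vector and $A$ is a set of coordinates, then $x|_A$ is obtained by replacing the entries outside $A$ by zero. The indicator vector of $A$ is $\one_A$, and $\|\cdot\|$ is the Euclidean norm. A set of nonnegative vectors is \emph{down-closed} if, together with $x$, it contains every $y$ with $0\le y\le x$.

In our strategies the cops pass their first turn unless they can capture at once. We call the resulting position \emph{time $0$}. \emph{Time $t$} is the position after the $t$-th move of the robber and the reply of the cops, and $r_t$ is the robber's vertex at that time.

\section{Fractional shadows}\label{sec:shadow}

A \emph{target} is a pair $(v,t)$, where $v\in V(G)$ and $t\ge0$ is an integer. The robber \emph{visits} it if $r_t=v$. A set of cops \emph{guards} a set $U$ of targets if they have a strategy under which a robber who visits $(v,t)\in U$ is captured by time $t$. Throughout this section we fix a finite set $\cL$ of targets, and vectors are indexed by $\cL$. Let
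$$A_i(a)=\{(v,t)\in\cL\colon\ d(a,v)\le t-i\}$$
be the set of targets that can be reached from $a$ at time $i$. If $a'\in N[a]$, then $A_{i+1}(a')\subseteq A_i(a)$. Moreover, every member of $A_i(a)$ other than $(a,i)$ lies in $A_{i+1}(a')$ for some $a'\in N[a]$.

We define the set $S_i(a,b)$ of \emph{fractional shadows} of a cop at $b$ against a robber at $a$ by downward induction on $i$. If $i$ exceeds all times occurring in $\cL$, let $S_i(a,b)=\{0\}$. Otherwise, $S_i(a,a)$ consists of all $x$ with $0\le x\le\one_{A_i(a)}$. For $a\ne b$, the set $S_i(a,b)$ consists of all $x\ge0$ that are supported on $A_i(a)\setminus\{(a,i)\}$ and satisfy
\begin{equation}\label{eq:def}
x|_{A_{i+1}(a')}\in\conv\bigcup_{b'\in N[b]}S_{i+1}(a',b')\qquad\text{for every } a'\in N[a].
\end{equation}
One can read $x_\ell$ as a promise: whichever way the robber goes to $\ell$, the cop captures him with probability at least $x_\ell$. Condition (\ref{eq:def}) says that every move of the robber has a random reply which, on average, keeps the promises that still matter. The following facts are immediate by induction.

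\begin{observation}\label{basic}
The set $S_i(a,b)$ is nonempty, compact, convex and down-closed. Its members have entries in $[0,1]$ and are supported on $A_i(a)\cap A_i(b)$.
\end{observation}

We can now prove the duality on which the paper rests.

\begin{thm}\label{dual}
Let $y\ge0$ be supported on $A_i(a)\cap A_i(b)$. If $\langle x,y\rangle\le1$ for every $x\in S_i(a,b)$, then $y\in S_i(b,a)$.
\end{thm}

\begin{proof}
We use downward induction on $i$, the claim being trivial for large $i$. If $a=b$, then taking $x=\one_{A_i(a)}$ shows that all entries of $y$ are at most $1$, as required.

Let $a\neq b$. Then $(b,i)\notin A_i(a)$, so $y$ has the required support. Fix $b'\in N[b]$ and put
$$y'=y|_{A_{i+1}(b')},\qquad Q=\conv\bigcup_{a'\in N[a]}S_{i+1}(b',a').$$
We have to show that $y'\in Q$. Suppose not. As $Q$ is compact, convex and contains $0$, there is a vector $z$ such that $\langle z,y'\rangle>1$ and $\langle z,w\rangle\le1$ for all $w\in Q$. Since $Q$ is down-closed, both properties survive if we replace by zero the negative entries of $z$ and its entries outside the support of $y'$. So we may assume that $z\ge0$ and that $z$ is supported on $A_i(a)\cap A_{i+1}(b')$.

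Let $a'\in N[a]$. The vector $z|_{A_{i+1}(a')}$ is supported on $A_{i+1}(b')\cap A_{i+1}(a')$, and its inner product with each member of $S_{i+1}(b',a')$ is at most $1$. By induction it belongs to $S_{i+1}(a',b')$. Thus $z$ satisfies (\ref{eq:def}), with the cop replying $b'$ to every move. Also $(a,i)\notin A_{i+1}(b')$, and hence $z\in S_i(a,b)$. But $\langle z,y\rangle>1$, a contradiction.
\end{proof}

From now on we write $A(a)=A_0(a)$ and $S(a,b)=S_0(a,b)$.

\begin{cor}\label{split}
For every nonempty $U\subseteq A(a)\cap A(b)$ there are $x\in S(a,b)$ and $y\in S(b,a)$ such that $x_\ell y_\ell=1/|U|$ for all $\ell\in U$.
\end{cor}

\begin{proof}
For each $\ell\in U$, some $x\in S(a,b)$ has $x_\ell>0$, since otherwise Theorem \ref{dual} would give $2\cdot\one_{\{\ell\}}\in S(b,a)$. By convexity, the maximum of $\prod_{\ell\in U}x_\ell$ over $S(a,b)$ is positive. Let $x$ attain it. Differentiating the logarithm of the product in the direction of any $x'\in S(a,b)$ gives $\sum_{\ell\in U}x'_\ell/x_\ell\le|U|$. So Theorem \ref{dual} applies to the vector $y$ with $y_\ell=1/(|U|x_\ell)$ on $U$ and zero elsewhere.
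\end{proof}

The next lemma turns fractional shadows into a deterministic strategy, and bounds the number of cops that take part in it.

\begin{lemma}\label{round}
Suppose that at time $0$ the robber is at $a$ and there are cops at $b_1,\dots,b_M$. Let $U\subseteq A(a)$ and $x^j\in S(a,b_j)$ for $1\le j\le M$. If
\begin{equation}\label{eq:pot}
\sum_{\ell\in U}\prod_{j=1}^M(1-x^j_\ell)<1,
\end{equation}
then some set of at most $|U|$ of these cops guards $U$.
\end{lemma}

\begin{proof}
For $Y\subseteq U$, let $\Gamma(Y)=\{j\colon\ A(b_j)\cap Y\ne\varnothing\}$. Choose $Y$ with $|Y|-|\Gamma(Y)|$ maximum. Then $|\Gamma(Y)|\le|Y|$, and $|\Gamma(Y')\setminus\Gamma(Y)|\ge|Y'|$ for every $Y'\subseteq U\setminus Y$. By Hall's theorem, each target in $U\setminus Y$ can be given its own cop outside $\Gamma(Y)$ who is able to reach it in time. That cop walks there and waits. It remains to show that the cops in $\Gamma(Y)$ guard $Y$.

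Until the robber is captured, we maintain at time $i$ positions $b_j$ and vectors $x^j\in S_i(r_i,b_j)$, for $j\in\Gamma(Y)$, such that
$$\Phi_i=\sum_{\ell\in Y\cap A_i(r_i)}\ \prod_{j\in\Gamma(Y)}(1-x^j_\ell)<1 .$$
This holds at time $0$ by (\ref{eq:pot}), because the shadows of the other cops vanish on $Y$. Suppose that it holds at time $i$ and that no cop is at $r_i$. Then $(r_i,i)\notin Y$, since this target would contribute $1$ to $\Phi_i$.

Now the robber moves to $r_{i+1}$. By (\ref{eq:def}), for each $j$ there is a random pair consisting of a vertex $b'_j\in N[b_j]$ and a vector in $S_{i+1}(r_{i+1},b'_j)$, such that the mean of the vector is $x^j|_{A_{i+1}(r_{i+1})}$. If these pairs are chosen independently, then the expectation of $\Phi_{i+1}$ is at most $\Phi_i$. The cops move according to an outcome with $\Phi_{i+1}<1$.
\end{proof}

\subsection*{More on fractional shadows}

Corollary \ref{split} says that, for each target in $U$, one of the two vertices protects it from the other with probability at least $|U|^{-1/2}$. We cannot choose which one. However, in a tournament only a few vertices can have small in-degree. This gives the following lemma, in which the number of exceptional targets does not depend on how many targets the robber can reach.

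\begin{lemma}\label{few}
Let $W\subseteq V(G)$ be nonempty, let $m\ge\max\{1,|\cL|\}$ and $\theta>0$, and put $h=(640\,\theta m)^2$. There are vectors $x^{ab}\in S(a,b)$, for $a,b\in W$, such that for all but at most $|W|/20$ vertices $a\in W$ the set
$$L(a)=\Big\{\ell\in A(a)\colon\ \frac1{|W|}\sum_{b\in W}x^{ab}_\ell<\theta\Big\}$$
has at most $h$ elements.
\end{lemma}

\begin{proof}
Let $h_j=16^jh$ and choose $J\ge1$ with $h_J\ge m$. We construct sets $W=W_J\supseteq\dots\supseteq W_0$ and, for $a\in W_j$, sets $U_j(a)\subseteq A(a)$ of size at most $h_j$. We begin with $U_J(a)=A(a)$.

Suppose that $W_j$ and the sets $U_j(a)$ are given, where $j\ge1$. For each unordered pair of distinct $a,b\in W_j$ with $U_j(a)\cap U_j(b)\ne\varnothing$, apply Corollary \ref{split} to this intersection. This gives $x^{ab,j}\in S(a,b)$ and $x^{ba,j}\in S(b,a)$. Put $x^{aa,j}=\one_{A(a)}$, and put $x^{ab,j}=0$ for all remaining pairs in $W$. Say that $b$ \emph{protects $\ell$ from $a$} if $x^{ab,j}_\ell\ge h_j^{-1/2}$. Whenever $\ell\in U_j(a)\cap U_j(b)$, one of $a$ and $b$ protects $\ell$ from the other, and this includes the case $a=b$.

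Let $D_j=2^j\theta|W|\sqrt{h_j}$. For $a\in W_j$, let $U_{j-1}(a)$ consist of the targets in $U_j(a)$ that fewer than $D_j$ vertices of $W$ protect from $a$. Suppose that a target $\ell$ lies in $U_{j-1}(a)$ for $p\ge1$ vertices $a$. Among these vertices there are at least $p(p+1)/2$ ordered pairs $(a,b)$ in which $b$ protects $\ell$ from $a$, and so $p<2D_j$. Hence $\sum_{a\in W_j}|U_{j-1}(a)|\le2D_jm$. Let $W_{j-1}$ be the set of $a\in W_j$ with $|U_{j-1}(a)|\le h_{j-1}$. Then
$$|W_j\setminus W_{j-1}|\le\frac{2D_jm}{h_{j-1}}=\frac{32\,\theta m}{2^j\sqrt h}\,|W|=\frac{|W|}{20\cdot2^j}.$$
This completes the construction, and shows that $|W\setminus W_0|\le|W|/20$.

Finally, let $x^{ab}=\sum_{j=1}^J2^{-j}x^{ab,j}$, which lies in $S(a,b)$ by Observation \ref{basic}. Let $a\in W_0$ and $\ell\in A(a)\setminus U_0(a)$. Then $\ell\in U_j(a)\setminus U_{j-1}(a)$ for some $j$, so $\sum_{b\in W}x^{ab}_\ell\ge2^{-j}D_jh_j^{-1/2}=\theta|W|$. Thus $L(a)\subseteq U_0(a)$.
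\end{proof}

\section{Graphs that need many cops}

This section contains two constructions, neither of which is used in the proof of the upper bound. The first explains why we guard targets and not subgraphs. Cops moving within an isometric subgraph $H$ \emph{guard} $H$ if, from some time on, they capture the robber whenever he enters $H$. It was shown in \cite{GM} that no bounded number of cops can guard every cop-win graph. The graphs used there have order exponential in the number of guards. In fact a linear number of guards may be necessary.

\begin{thm}\label{sun}
For every $p\ge1$ there is a graph $G$ with an isometric, chordal and outerplanar subgraph $H$ of order $5\cdot2^p-4$ that cannot be guarded by fewer than $2^{p-1}$ cops.
\end{thm}

\begin{proof}
A \emph{sun} consists of a triangle and three \emph{tips}, each joined to the ends of a different edge of the triangle. Let $B$ be the complete binary tree with $2^p$ leaves. For each internal node of $B$ take a sun, and assign distinct tips to the edges of $B$ at that node. Identify two tips if they are assigned to the same edge, and identify the tip assigned to a pendant edge with its leaf. The resulting graph $H$ is chordal and outerplanar, and has the stated order.

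Let $T$ be a copy of $B$ in which each edge between internal nodes is subdivided once. Form $G$ by gluing $T$ to $H$ along the leaves. In both $T$ and $H$, the distance between two leaves is twice the number of internal nodes of $B$ between them. Hence $H$ is isometric in $G$.

Fix a guarding strategy. The robber waits at the root of $T$ until the guards are ready, and then walks straight to a leaf. For a given cop, let $\varphi(z)\in V(H)$ be his position after he has answered the robber's arrival at $z\in V(T)$; at the root, take his position when the walk begins. The map $\varphi$ does not increase distances, and every leaf must be fixed by the map of some cop. So it suffices to show that $\varphi$ fixes at most two leaves.

Suppose that it fixes $u_1,u_2,u_3$. Let $z$ be their median in $T$, and let $t_i$ be the tip of the sun at $z$ that leads to $u_i$. Then $d(\varphi(z),u_i)\le d_T(z,u_i)=1+d(t_i,u_i)$ for each $i$. But for every vertex $w$ of $H$ there is an $i$ such that $d(w,t_i)\ge2$ and all paths of $H$ from $w$ to $u_i$ contain $t_i$. This is a contradiction.
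\end{proof}

The second construction shows that the saving in (\ref{eq:intro}) cannot be more than linear in $k$. We use the theorem of Marcus, Spielman and Srivastava \cite{MSS} that every $d$-regular bipartite graph, $d\ge3$, has a $2$-lift whose new eigenvalues have absolute value at most $2\sqrt{d-1}$.

\begin{thm}\label{lower}
If $k\ge1$ and $n\ge2^{42}k^2$, then there is a connected graph $G$ of order $n$ with $c_k(G)\ge2^{-29}n/k$.
\end{thm}

\begin{proof}
Let $q$ be a power of $2$ with $2^{19}k\le q<2^{20}k$, and let $d=q+1$. The incidence graph of the projective plane of order $q$ has eigenvalues $\pm d$ and $\pm\sqrt q$, and its order is between $d^2$ and $n$. By repeated $2$-lifts we obtain a connected $d$-regular bipartite graph $H$ without $4$-cycles, of order $m\ge d^2$ with $n/2<m\le n$, whose eigenvalues other than $\pm d$ have absolute value at most $2\sqrt d$. Add pendant vertices to get a graph $G$ of order $n$. A robber who stays in $H$ can treat a cop on a pendant vertex as standing on its neighbor, so $c_k(G)\ge c_k(H)$. It is therefore enough to show that the robber evades any nonempty set of at most $m/(100(d+1))$ cops in $H$.

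For a function $g$ on $V(H)$, let $Pg(v)$ be its average over $N(v)$. Write $P=P_1+P_2$, where $P_1g(v)$ is the average of $g$ over the color class not containing $v$. Then $\|P_2g\|\le2\|g\|/\sqrt d$. If $g$ is supported on a set $Z$, then $|P_1g(v)|\le2\sqrt{|Z|}\,\|g\|/m$ for every $v$. Consequently, if also $|Z|\le m/25$, then
\begin{equation}\label{eq:contract}
\|(Pg)|_Z\|\le\Big(\frac{2|Z|}m+\frac2{\sqrt d}\Big)\|g\|\le\frac18\|g\|.
\end{equation}

Let $D$ be the union of the closed neighborhoods of the cops, so that $|D|\le m/100$. Put $\psi(y)=\min\{1,\max\{0,4y-1\}\}$. The sequence given by $f_0=\one_D$ and $f_{i+1}=\max\{\one_D,\psi(Pf_i)\}$ increases to a function $f$ with
$$f=\max\{\one_D,\psi(Pf)\}.$$
We call $f$ the \emph{danger}. Its support has fewer than $2|D|$ vertices. Indeed, a vertex outside $D$ enters the support only after more than $d/4$ of its neighbors have done so. If $Z$ consisted of the first $2|D|$ vertices to enter, we would have $\langle\one_Z,P\one_Z\rangle>|Z|/4$, contrary to (\ref{eq:contract}).

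The robber starts outside the support of $f$, and always ends his turn at a vertex $r$ with $f(r)\le1/2$. At such a vertex we have $r\notin D$ and $Pf(r)\le3/8$. Suppose that at most $k$ cops move. Let $f'$ be the new danger, let $g=f'-f$, and let $T$ be the union of the closed neighborhoods of the old and new positions of the cops that moved. Then $|T|\le4kd$. None of those positions is $r$, and $H$ has girth at least $6$, so $|T\cap N(r)|\le2k$. Moreover,
\begin{equation}\label{eq:point}
|g|\le\one_T+4|Pg|.
\end{equation}
The support of $g$ has at most $m/25$ vertices. So (\ref{eq:contract}) and (\ref{eq:point}) give $\|g\|\le\sqrt{|T|}+\|g\|/2$, and hence $\|g\|\le4\sqrt{kd}$.

Each of $|P_1g|$ and $|P_2g|$ has average at most $2\|g\|/d$ over $N(r)$. For the first this follows from $m\ge d^2$, and for the second from the Cauchy--Schwarz inequality. Averaging (\ref{eq:point}) over $N(r)$, we obtain
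$$|Pg(r)|\le\frac{2k}d+\frac{16\|g\|}d\le\frac{2k}d+64\sqrt{\frac kd}<\frac18 .$$
Thus $Pf'(r)<1/2$, and the robber can move to a neighbor $r'$ with $f'(r')\le1/2$.
\end{proof}

\section{The $k$-cops-move number of connected graphs}\label{sec:main}

Let $G$ be a connected graph of order $n$, and let $2\le k\le n$. Put $\Lambda=\ln(20k)$, and define positive reals $s$ and $h$ by
\begin{equation}\label{eq:param}
h=(2560\,\Lambda s)^2,\qquad k=160\,sh .
\end{equation}
Thus $s=\Theta(k^{1/3}/\log^{2/3}k)$. We assume for now that $s\ge1$, and we put $M=\lceil n/s\rceil$. Since $s\le k\le n$, we have $M\le2n/s$.

The plan is to give each vertex $v$ a time $\rho(v)$, at which the ball around $v$ is about to become large. Few targets can be reached before their times, whereas many cops can reach any target after its time. Every walk of the robber has to cross from one kind of target to the other. Fractional shadows will guard all but $h$ of the targets at which we intercept him, and each remaining target will get a cop of its own.

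Let $X\subseteq V(G)$. A placement of cops \emph{traps} a vertex $a$ if at most $k$ of these cops can capture a robber who is at $a$ at time $0$ and stays in $X$, while all other cops stand still.

\begin{lemma}\label{trap}
Suppose that $|N[v]\cap X|\le80s$ for every $v\in V(G)$. If $W\subseteq V(G)$ and $|W|>n/s$, then some placement of $2M$ cops traps at least $\frac45|W|$ vertices of $W$.
\end{lemma}

\begin{proof}
Let $K=\lceil k|W|/(80n)\rceil$. Since $k\le n$ and $k|W|/(80n)>k/(80s)=2h$, we have $2\le K\le|W|$. For each vertex $v$, let $\rho(v)\ge0$ be the largest integer such that $|N^{\rho(v)}[v]\cap W|<K$. The values of $\rho$ at adjacent vertices differ by at most $1$.

Call a target $(v,t)$ \emph{early} if $t-\rho(v)\in\{-1,0\}$, and \emph{late} if $t-\rho(v)\in\{1,2\}$. Let $\cL$ be the set of all early and late targets, so that $|\cL|\le4n$. Along an infinite walk of the robber, the quantity $t-\rho(r_t)$ is initially at most $0$, increases by at most $2$ in each step, and tends to infinity. Hence
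\begin{equation}\label{eq:cross}
\text{there is a $t$ such that $(r_t,t)$ is early and $(r_{t+1},t+1)$ is late.}
\end{equation}

An early target belongs to $A(a)$ for at most $K-1\le k|W|/(80n)$ vertices $a\in W$, and there are at most $2n$ early targets. So for all but at most $|W|/20$ vertices $a\in W$, the set $A(a)$ contains at most $k/2$ early targets. Apply Lemma \ref{few} with $m=4n$ and $\theta=\Lambda s/n$; the value of $h$ there agrees with (\ref{eq:param}). We obtain vectors $x^{ab}$ and sets $L(a)$. Call $a\in W$ \emph{good} if $A(a)$ contains at most $k/2$ early targets and $|L(a)|\le h$. At least $\frac9{10}|W|$ vertices are good.

For a good vertex $a$, let $Z(a)\subseteq A(a)$ consist of
\begin{itemize}
\item the early targets in $A(a)\setminus L(a)$, and
\item the late targets $(v,t+1)$ such that $v\in N[u]\cap X$ for some early target $(u,t)\in L(a)$.
\end{itemize}
Then $|Z(a)|\le k/2+80sh=k$. By (\ref{eq:cross}), a robber who starts at $a$, stays in $X$ and is never captured visits a target in $Z(a)$. So $a$ is trapped if $Z(a)$ can be guarded by at most $|Z(a)|$ cops.

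Place two teams of $M$ cops each on independent, uniformly random vertices of $W$, and fix a good vertex $a$. Let $b_1,\dots,b_M$ be the positions of the first team. By independence and the definition of $L(a)$,
$$\mathbb{E}\sum_{\ell\in Z(a)\setminus L(a)}\ \prod_{j=1}^M\big(1-x^{ab_j}_\ell\big)\le ke^{-M\theta}\le ke^{-\Lambda}=\frac1{20}.$$
By Markov's inequality and Lemma \ref{round}, with probability at least $19/20$ the set $Z(a)\setminus L(a)$ is guarded by at most $|Z(a)\setminus L(a)|$ cops of the first team.

Every target $(v,t)\in Z(a)\cap L(a)$ is late, so $|N^t[v]\cap W|\ge K$. The number of cops of the second team in $N^t[v]$ is therefore binomial with mean at least $MK/|W|\ge k/(80s)=2h$. By Chernoff's bound, it is less than $h$ with probability at most $e^{-h/4}$. There are at most $h$ such targets, and $he^{-h/4}<1/20$. Hence, with probability at least $19/20$, each of them can be reached in time by at least $h$ cops of the second team. In that case we greedily assign a different cop to each of these targets, and he walks there and waits.

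Thus each good vertex is trapped with probability at least $9/10$. The expected number of trapped vertices is at least $\frac{81}{100}|W|$, and the lemma follows.
\end{proof}

\begin{thm}\label{main}
There is an absolute constant $C$ such that, for every connected graph $G$ of order $n$ and every integer $k$ with $2\le k\le n$,
$$c_k(G)\le\frac{Cn\log^{5/3}k}{k^{1/3}}.$$
This number of cops has a winning strategy in which at most $k$ cops move in each turn and at most $k+1$ cops ever move.
\end{thm}

\begin{proof}
If $s<1$, then $k$ is bounded by an absolute constant. In this case we put a cop on every vertex and choose $C$ large enough. Assume that $s\ge1$.

Start with $X=V(G)$. While some vertex $v$ has $|N[v]\cap X|>80s$, place a cop on $v$ and remove $N[v]$ from $X$. This uses at most $n/(80s)$ cops, whom we call \emph{sentries}. The final set $X$ satisfies the hypothesis of Lemma \ref{trap}, and every vertex outside $X$ is within distance $1$ of a sentry.

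Let $W_0=V(G)$. While $|W_i|>n/s$, add $2M$ cops by applying Lemma \ref{trap} to $W_i$, and let $W_{i+1}$ be the set of vertices of $W_i$ that they do not trap. Since $|W_{i+1}|\le|W_i|/5$, this stops after at most $1+\ln s$ steps. Finally, put a cop on every vertex of the last set $W_i$. The total number of cops is at most
$$\frac n{80s}+\frac{4n}s(1+\ln s)+\frac ns=O\left(\frac{n\log^{5/3}k}{k^{1/3}}\right).$$

Every vertex is now occupied or trapped. Once the robber has chosen his starting vertex, the at most $k$ cops that trap it follow their strategy, and all other cops stand still. If the robber stays in $X$, these cops capture him. If he is ever outside $X$, then in the next turn a single sentry moves and captures him.
\end{proof}

\end{document}
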